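\documentclass[11pt, a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\e}{\mathfrak{e}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
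\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\title[Mock modular forms and prime twists]{Transcendental coefficients of mock modular forms and prime twists of modular $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a harmonic Maass form of weight $1/2$ with algebraic principal part, whose shadow corresponds to a newform $G$ of weight $2$. We show that the holomorphic coefficients of $f$ of prime index are transcendental on a Chebotarev set of primes. If a mod $2$ Galois representation of $G$ has image $\SL_{2}(\F)$ with $|\F|\geq 8$, then the prime indices with an algebraic coefficient have upper density at most $2/(|\F|-1)$. In this case the transcendence conjecture of Bruinier and Ono holds along the primes, up to an error which is exponentially small in the degree of $\F$. We deduce this from the corresponding results towards Goldfeld's conjecture for the prime twists of $G$, which we prove for both signs of the functional equation.
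\end{abstract}

\maketitle

\section{Introduction}

The arithmetic nature of a mock modular form of weight $1/2$ depends on its shadow. Bruinier and Schwagenscheidt \cite{BS} proved that its coefficients are algebraic if its principal part is algebraic and its shadow is a linear combination of unary theta functions. For shadows orthogonal to these, Bruinier and Ono \cite{BO} conjectured that almost all non-zero coefficients are transcendental. They showed that, if the shadow corresponds to a newform $G$ of weight $2$, the coefficient at a fundamental discriminant $\Delta$ is transcendental precisely when $L'(G,\chi_{\Delta},1)\neq 0$. Their conjecture is therefore a form of Goldfeld's conjecture \cite{Goldfeld} that almost all quadratic twists of $G$ have analytic rank at most one.

For $G$ with rational coefficients, a proof of Goldfeld's conjecture was recently announced by OpenAI \cite{OAI}, building on the work of Smith \cite{Smith}; see also Burungale and Tian \cite{BT}. Smith's method uses that a typical integer has many prime factors, and it gives no information on primes. Prime twists have been studied since Heegner \cite{Heegner}, but the unconditional positive density results that we know of need special properties of $G$. For instance, Ono and Skinner \cite{OS} treated rank zero for the elliptic curves of conductor at most $100$. Coates, Li, Tian and Zhai \cite{CLTZ} and Kriz and Li \cite{KL} obtained rank one under hypotheses which ensure that some Heegner point is not divisible by $2$.

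In this paper we obtain a positive density for every newform of weight $2$, and a density close to one if the Galois image modulo $2$ is large. We describe the results under three headings.

\subsection*{Transcendental coefficients of prime index} Let $f$ be a vector valued harmonic Maass form of weight $1/2$ with algebraic principal part, whose shadow corresponds to a newform $G \in S_{2}(N)$. We show that its holomorphic coefficients $c_{f}^{+}(p,r)$ are transcendental for all primes $p$ in a Chebotarev set.

For a prime $\lambda\mid 2$ of the coefficient field of $G$, let $\varrho_{\lambda}$ be the associated residual Galois representation. If its image is not solvable, then it is $\SL_{2}(\F_{\lambda})$ for a finite field $\F_{\lambda}$. For $|\F_{\lambda}|\geq 8$ we prove that
\begin{align}\label{IntroBound}
\limsup_{X \to \infty}\frac{\#\{p \leq X : c_{f}^{+}(p,r) \text{ is algebraic}\}}{\#\{p \leq X\}} \leq \frac{2}{|\F_{\lambda}|-1},
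\end{align}
where $p$ runs through the primes which occur as indices (see Theorem~\ref{Transcendence}). The bounds coming from several primes $\lambda$ multiply if the kernels of the $\varrho_{\lambda}$ are distinct. We stress that we do not reach density zero in \eqref{IntroBound}, and that we do not prove the conjecture of Bruinier and Ono itself, which concerns all indices.

\subsection*{Prime twists of modular $L$-functions} Let $G$ be any newform of weight $2$ with trivial character, and let $m\neq 0$ be an integer. We show that
\[
\ord_{s=1}L(G,\chi_{mp},s) \leq 1
\]
for all $p$ in a Chebotarev set, and that the exceptional primes satisfy the bound in \eqref{IntroBound} under the same hypothesis on $\lambda$ (see Theorem~\ref{PrimeTwists}). Here we may prescribe finitely many quadratic residue symbols of $p$, so both signs of the functional equation are covered. We make no assumption on Selmer groups, on the divisibility of Heegner points, or on the behaviour of $G$ at the prime $2$.

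\subsection*{Modular forms of weight $3/2$ modulo $2$} We reduce Heegner points modulo a suitable inert prime and obtain the coefficients of a holomorphic modular form of weight $3/2$ (see Theorem~\ref{HeegnerForm}). After the subtraction of one unary theta function, the smallest $2$-adic valuation of its coefficients is attained on a Chebotarev set of primes (see Theorem~\ref{PrimeCoefficients}).

The main new point is the determination of the Galois group which governs this set. The Hecke relations in weight $3/2$ force it to lie in $\SL_{2}$ of a local ring in which every non-unit has square zero. It follows that the normalized coefficients are linear combinations of Pfaffians of a uniformly distributed alternating matrix over $\F_{\lambda}$. Such a combination rarely vanishes, whatever the size of the matrix.

Several ingredients are due to others. The passage to integral weight modulo $2$ is the method of Ono and Skinner \cite{OS}. Together with trace identities it is also used in \cite{OAI} and \cite{BT}, and \cite{OAI} works with Heegner points twisted by genus characters as well. The use of the trace identity to find non-zero coefficients at primes goes back to Bella\"iche \cite{Bellaiche}. The link between reductions of CM-points and ternary theta functions is due to Gross \cite{GrossHeights}, and it underlies the Jochnowitz congruences of Bertolini and Darmon \cite{BD}. Our inert primes are of the kind introduced by Kolyvagin.

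\medskip

Section 2 collects the results that we quote. Sections 3 and 4 treat modular forms of weight $3/2$ and Heegner points, and Section 5 contains the applications.

\section{Preliminaries}

We view $\Qbar$ as a subfield of $\C$. Given an embedding $\Qbar \to \Qbar_{2}$, we write $v$ for the induced valuation with $v(2) = 1$. For an odd prime $p$ we put $p^{*} = (-1)^{(p-1)/2}p$.

\subsection{Square classes and Chebotarev sets} Let $M$ be a positive multiple of $8$. A \emph{square class} modulo $M$ is the set of positive integers in a coset of the squares in $(\Z/M\Z)^{\times}$. This notion only depends on the prime divisors of $M$.

Let $\calG_{M}$ be the Galois group of the maximal extension of $\Q$ unramified outside $M\infty$, and let $\calG_{M}^{2}$ be the closed subgroup generated by the squares. Then $p \mapsto \Frob_{p}$ identifies the square classes modulo $M$ with the cosets of $\calG_{M}^{2}$. A \emph{Chebotarev set} consists of the primes $p \nmid M$ whose Frobenius lies in a given non-empty, open and closed, conjugation invariant subset of some $\calG_{M}$. It has positive natural density. Densities \emph{in} a square class are taken relative to the primes in that class.

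\subsection{Newforms}\label{Newforms} Let $G = \sum a_{n}q^{n} \in S_{2}(N)$ be a normalized newform for $\Gamma_{0}(N)$, and let $\calO_{G}$ be the ring of integers of its coefficient field. For a prime $\lambda \mid 2$ of $\calO_{G}$ let
\[
\varrho_{\lambda}:\Gal(\Qbar/\Q) \to \SL_{2}(\overline{\F}_{2})
\]
be the semisimple representation with $\tr \varrho_{\lambda}(\Frob_{p}) = a_{p} \bmod \lambda$ for $p \nmid 2N$, and let $\F_{\lambda}$ be the field generated by its traces. We call $\lambda$ \emph{large} if $|\F_{\lambda}|\geq 8$ and the image of $\varrho_{\lambda}$ is conjugate to $\SL_{2}(\F_{\lambda})$. By Dickson's theorem, the second condition holds as soon as the image is not solvable.

For $m \neq 0$ let $\chi_{m}$ be the character of $\Q(\sqrt{m})$, and put $\ord(G,m) = \ord_{s=1}L(G,\chi_{m},s)$. We need the following case of the theorem of Friedberg and Hoffstein (\cite{FH}, Theorem~B). There are infinitely many fundamental discriminants $d$ with $\ord(G,d) \leq 1$ which have a prescribed sign and prescribed classes in $\Q_{p}^{\times}/\Q_{p}^{\times 2}$ for finitely many $p$.

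\subsection{Modular forms of weight $3/2$}\label{HalfIntegral} We use the spaces $M_{3/2}(M,\nu)$ of Shimura and the following standard facts (see \cite{Shimura}, Propositions~1.5, 2.1, 2.2 and Lemma~3.6).
\begin{enumerate}
\item Multiplication by $\theta = \sum_{n \in \Z}q^{n^{2}}$ maps $M_{3/2}(M,\nu)$ to $M_{2}(M,\nu)$. These spaces vanish for odd $\nu$. For even $\nu$ the unary theta function
\[
\vartheta_{\nu} = \sum_{n \geq 1}\nu(n)\chi_{-4}(n)nq^{n^{2}}
\]
lies in $M_{3/2}(4M^{2},\nu)$.
\item Let $(L,Q)$ be a positive definite integral ternary lattice. Let $\phi$ be a function on $L/RL$ with $\phi(ax) = \omega(a)\phi(x)$ for $(a,R) = 1$ and a Dirichlet character $\omega$. Then $\sum_{x\in L}\phi(x)q^{Q(x)}$ is a modular form of weight $3/2$, whose level only involves primes dividing $2R\det L$. Its character is $\omega^{\pm 1}$ times a quadratic character determined by $L \otimes \Q$.
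\item Replacing the coefficients $c(n)$ by $c(mn)$, or restricting them to a square class modulo $m$, gives a modular form again. The character changes by a quadratic character at most, and only prime divisors of $m$ are added to the level.
\end{enumerate}

\subsection{Heegner points}\label{HeegnerPoints} We choose an abelian variety $A/\Q$ with an action of $\calO_{G}$ in the isogeny class attached to $G$, and a surjection $J_{0}(N) \to A$ under which $T_{p}$ corresponds to $a_{p}$. Let $\Phi: X_{0}(N) \to A$ be the induced map with $\Phi(\infty) = 0$. Reduction at two good primes shows that a single integer kills the torsion of $A$ over all number fields of degree at most $4$. We replace $\Phi$ by its multiple by this integer.

A \emph{Heegner pair} $(d,\Delta)$ consists of coprime odd fundamental discriminants $d,\Delta \neq 1$ of opposite signs, such that all primes dividing $N$ split in $\Q(\sqrt{D})$, where $D = d\Delta$. For $\beta \in \Z/2N\Z$ with $\beta^{2} \equiv D \ (4N)$ let $\calQ^{+}_{N,D,\beta}$ be the set of positive definite forms $Q = [a,b,c]$ of discriminant $D$ with $N \mid a$ and $b \equiv \beta \ (2N)$. Let $z_{Q} = (-b+\sqrt{D})/2a$, and let $\chi_{\Delta}(Q)$ be the value of $\chi_{\Delta}$ at any integer prime to $\Delta$ represented by $Q$. We put
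\[
y_{\beta}(d,\Delta) = \sum_{Q \in \calQ^{+}_{N,D,\beta}/\Gamma_{0}(N)}\chi_{\Delta}(Q)\Phi(z_{Q}) \in A\big(\Q(\sqrt{d},\sqrt{\Delta})\big).
\]
By our normalization of $\Phi$, this point is zero or has infinite order. The action of the Atkin-Lehner involutions and of the Galois group on Heegner points (see \cite{GrossHeegner}, Sections 4 and 5) shows that it only changes by a sign if we change $\beta$ or apply an element of $\Gal(\Qbar/\Q)$.

The product $L(G,\chi_{d},s)L(G,\chi_{\Delta},s)$ has an odd functional equation. The formula of Gross and Zagier (\cite{GZ}, Theorem~I.6.3), applied to the genus character, gives
\begin{align}\label{GrossZagier}
y_{\beta}(d,\Delta) \neq 0 \quad \Longleftrightarrow \quad \ord(G,d)+\ord(G,\Delta) = 1.
\end{align}

\subsection{Harmonic Maass forms}\label{Maass} We follow the notation of \cite{BS}. Let $\rho$ be the Weil representation for $\Z/2N\Z$ with the quadratic form $r^{2}/4N$. We fix a sign $\epsilon$, and put $\tilde{\rho} = \rho$ if $\epsilon = 1$ and $\tilde{\rho} = \bar{\rho}$ if $\epsilon = -1$. Let $H_{1/2,\tilde{\rho}}$ be the space of harmonic Maass forms $f$ of weight $1/2$ for $\tilde{\rho}$ whose shadow $\xi_{1/2}f$ is a cusp form. We write the holomorphic part as
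\[
f^{+} = \sum_{r(2N)}\sum_{\epsilon n \equiv r^{2}(4N)}c_{f}^{+}(n,r)q^{n/4N}\e_{r}.
\]
A prime $p \nmid 2N$ is called \emph{admissible} if it occurs as an index, that is, if $\epsilon p$ is a square modulo $4N$. This is a condition on its square class modulo $8N$, and it implies $\epsilon p = p^{*}$.

We quote the following from \cite{BO}, Section 7. Under the Shimura correspondence, the newforms $g$ of weight $3/2$ for the dual of $\tilde{\rho}$ correspond to the newforms $G \in S_{2}(N)$ with root number $-\epsilon$. The form $g$ is determined up to a scalar by its Hecke eigenvalues, and we take its coefficients in the coefficient field of $G$. There is an $f_{g} \in H_{1/2,\tilde{\rho}}$ with algebraic principal part and shadow $g/(g,g)$, and by \cite{BO}, Theorem~7.8, we have
\begin{align}\label{BruinierOno}
c_{f_{g}}^{+}(p,r) \text{ is transcendental} \quad \Longleftrightarrow \quad L'(G,\chi_{p^{*}},1) \neq 0
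\end{align}
for admissible $p$ and $r^{2}\equiv p^{*} \ (4N)$. Note that $\ord(G,p^{*})$ is odd for these primes.

\section{Coefficients of prime index of modular forms of weight $3/2$}

In this section we fix an embedding $\Qbar \to \Qbar_{2}$. Our goal is the following result.

\begin{Theorem}\label{PrimeCoefficients}
Let $g = \sum c(n)q^{n} \in M_{3/2}(M,\nu)$, where $8 \mid M$ and the order of $\nu$ is a power of $2$. Suppose that the $c(n)$ are integers in a number field and vanish outside a square class $\calC$ modulo $M$. Let $e$ be a real number with $v(c(n_{0})) < e$ for some non-square $n_{0}$.
\begin{enumerate}
\item There is a Chebotarev set $\calP \subset \calC$ such that $v(c(p)) < e$ for all $p \in \calP$.
\item Let $G\in S_{2}(N)$ be a newform with $N \mid M$, such that the prime $\lambda$ of $\calO_{G}$ determined by $v$ is large. Suppose that for all distinct primes $p,p' \nmid M$ there are roots of unity $\zeta,\zeta'$ of $2$-power order with
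\begin{align}\label{HeckeCongruence}
v\big(c(p'p^{2})-(\zeta a_{p}+\zeta')c(p')\big) \geq e.
\end{align}
Then $\calP$ can be chosen with density at least $1-2/(|\F_{\lambda}|-1)$ in $\calC$. Moreover, membership in $\calP$ only depends on $\Pi(\Frob_{p})$, where $\Pi$ is a continuous homomorphism from $\calG_{M}$ to a finite group such that $\ker \Pi$ is a subgroup of $2$-power index in $\ker \varrho_{\lambda}$ and $\Pi(\calG_{M}^{2})$ is perfect.
\end{enumerate}
\end{Theorem}

\begin{Example}
Let $g$ be the restriction of $\theta^{3}$ to the exponents $n \equiv 1 \ (8)$. Its coefficient at a prime $p\equiv 1 \ (8)$ is $12h(-4p)$, and
\[
g - 6\sum_{n \geq 1}\chi_{-4}(n)nq^{n^{2}} = 48q^{9}+48q^{17}+48q^{33}+96q^{41}+\dots
\]
The set $\calP$ constructed below consists of the primes $p \equiv 1 \ (8)$ with $h(-4p) \equiv 4 \ (8)$. That this is a Chebotarev set is a theorem of Barrucand and Cohn \cite{BC}.
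\end{Example}

For the second item we need two lemmas. Let $k$ be a finite field of characteristic $2$ with a subfield $\F$. Let $\T = k \oplus \m$ be a finite commutative local $k$-algebra with $x^{2} = 0$ for all $x \in \m$. For an $\F$-subspace $X \subset \m$ we let $Z_{X}$ be the subgroup of $1+\m$ generated by the elements $1+x$ with $x \in X$. We identify $1+\m$ with a group of scalar matrices in $\SL_{2}(\T)$, and we write $n_{+}(b) = \left(\begin{smallmatrix}1 & b \\ 0 & 1\end{smallmatrix}\right)$ and $n_{-}(c) = \left(\begin{smallmatrix}1 & 0 \\ c & 1\end{smallmatrix}\right)$.

The first lemma is close to the structure theorem of Manoharmayum \cite{Manoharmayum}. We give a direct proof.

\begin{Lemma}\label{GroupLemma}
Suppose that $|\F| \geq 8$, and let $H \subset \SL_{2}(\T)$ be a subgroup with image $\SL_{2}(\F)$ modulo $\m$. After a conjugation in $\GL_{2}(\T)$, there is an $\F$-subspace $X \subset \m$ such that
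\[
H_{0} = Z_{X}\, n_{-}(X)\, n_{+}(X)\SL_{2}(\F)
\]
is a perfect subgroup of $H$, and $H = ZH_{0}$ for a group $Z \subset 1+\m$. In particular, $H_{0}$ is the subgroup of $H$ generated by the squares.
\end{Lemma}

\begin{proof}
Let $\mathcal{K}$ be the kernel of $\SL_{2}(\T) \to \SL_{2}(k)$. Each of its elements can be written uniquely as $z\,n_{-}(c)n_{+}(b)$ with $z \in 1+\m$ and $b,c \in \m$. For $b,c \in \m$ and $y \in k$ we compute
\begin{align}
\begin{split}\label{Commutation}
n_{+}(b)n_{-}(c) &= (1+bc)\,n_{-}(c)n_{+}(b), \\
n_{+}(y)n_{-}(c)n_{+}(y)^{-1} &= (1+yc)\,n_{-}(c)n_{+}(y^{2}c), \\
n_{-}(y)n_{+}(b)n_{-}(y)^{-1} &= (1+yb)\,n_{-}(y^{2}b)n_{+}(b).
\end{split}
\end{align}
Hence the coordinates $(b,c)$ define a homomorphism $\pr: \mathcal{K} \to \m \oplus \m$ with kernel $1+\m$. Conjugation by an element of $\SL_{2}(\T)$ acts on $\m \oplus \m$ by the matrix obtained by reducing modulo $\m$ and squaring the entries. If $(b,c)$ lies in $\pr(H \cap \mathcal{K})$, then so do $(y^{2}c,0)$ and $(0,y^{2}b)$ for all $y \in \F$. It follows that $\pr(H \cap \mathcal{K}) = X \oplus X$ for an $\F$-subspace $X$.

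Since $\mathcal{K}$ is a $2$-group, the Schur-Zassenhaus theorem allows us to assume that $H$ contains the diagonal torus of $\SL_{2}(\F)$. Taking commutators and conjugates with this torus, we find for every scalar matrix $z$ and every $w \in \T$ that
\begin{align}\label{TorusTrick}
z\,n_{\pm}(w) \in H \quad \Longrightarrow \quad n_{\pm}(\F w) \subset H.
\end{align}
In particular $n_{\pm}(X) \subset H$.

For $y \in \F$ we choose $\kappa \in \mathcal{K}$ with $\kappa\, n_{+}(y) \in H$, and let $c(y) \in \m/X$ be the class of the second coordinate of $\pr(\kappa)$. It is well defined and additive in $y$. Conjugation with the torus gives $c(\alpha^{2}y) = \alpha^{-2}c(y)$ for $\alpha \in \F^{\times}$, so $c(y) = c(1)/y$ for $y \neq 0$. The relation $c(1+y) = c(1)+c(y)$ now yields $(y^{2}+y+1)c(1) = 0$ for $y \neq 0,1$. As $|\F| \geq 8$, we obtain $c(1) = 0$.

Thus $H$ contains an element $z\,n_{+}(1+b)$ with $b \in \m$. We conjugate $H$ by $\diag(1+b,1)$, which fixes the torus, and define $X$ with respect to the new group. By \eqref{TorusTrick} we then have $n_{+}(\F) \subset H$. The same argument for lower triangular matrices gives $n_{-}(\F(1+b')) \subset H$ for some $b' \in \m$. The element
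\[
w = n_{+}(1)n_{-}(1+b')n_{+}(1) = \begin{pmatrix}b' & 1+b' \\ 1+b' & b'\end{pmatrix} \in H
\]
satisfies
\[
w\,n_{+}(y)w^{-1}\, n_{-}(y(1+b')) = (1+yb')\,n_{-}((y^{2}+y)b').
\]
Taking $y \in \F\setminus \F_{2}$ we see that $b' \in X$. Hence $H$ contains $n_{-}(\F)$, and therefore $\SL_{2}(\F)$.

The relations \eqref{Commutation} now show that $Z_{X} \subset H$, and that $H_{0}$ is the group generated by $n_{\pm}(X)$ and $n_{\pm}(\F)$. These generators are commutators with the torus, so $H_{0}$ is perfect. Finally, $H = ZH_{0}$ with $Z = H \cap (1+\m)$, and $Z$ has exponent at most $2$.
\end{proof}

\begin{Lemma}\label{PfaffianLemma}
Let $X \subset \m$ be an $\F$-subspace. Let $\mu: \T \to k$ be a $k$-linear map which is non-zero on the $k$-subalgebra generated by $X$. Then the proportion of $z \in Z_{X}$ with $\mu(z) = 0$ is at most $1/(|\F|-1)$.
\end{Lemma}

\begin{proof}
Let $x_{1},\dots,x_{n}$ be an $\F$-basis of $X$. For an alternating matrix $B = (b_{ij})_{0 \leq i,j\leq n}$ over $\F$ we put
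\[
z(B) = \bigg(1+\sum_{j=1}^{n}b_{0j}x_{j}\bigg)\prod_{1 \leq i < j \leq n}(1+b_{ij}x_{i}x_{j}) = \sum_{I}\Pf_{I}(B)\prod_{i \in I\setminus\{0\}}x_{i}.
\]
Here $I$ runs through the subsets of $\{0,\dots,n\}$ of even size. The Pfaffian $\Pf_{I}(B)$ is the sum over the perfect matchings of $I$ of the products of the corresponding entries.

For $x,x' \in X$ we have $(1+x)(1+x') = (1+x+x')(1+xx')$, and $(x,x') \mapsto 1+xx'$ is a homomorphism in each variable. Hence $z(B) \in Z_{X}$, and $z(B)z(B') = z(B'')$ with
\[
b''_{0j} = b_{0j}+b'_{0j}, \qquad b''_{ij} = b_{ij}+b'_{ij}+b_{0i}b'_{0j}+b_{0j}b'_{0i} \qquad (i,j \geq 1).
\]
For fixed $B$ the map $B' \mapsto B''$ is bijective. So if $B$ is uniformly distributed, then $z(B)$ is uniformly distributed on $Z_{X}$. By our assumption,
\[
\mu(z(B)) = \sum_{I}\mu_{I}\Pf_{I}(B)
\]
with coefficients $\mu_{I} \in k$ that are not all zero.

Let $2m$ be the largest size of a set $I$ with $\mu_{I} \neq 0$. We show by induction on $m$ that any such sum vanishes with probability at most $\sum_{i=1}^{m}|\F|^{1-2i}$, which implies the lemma. The case $m = 0$ is clear.

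For $m \geq 1$ choose $I$ of size $2m$ with $\mu_{I} \neq 0$, and fix all entries $b_{ij}$ with $\{i,j\} \not\subset I$. The sum takes the form $\sum_{J \subset I}\mu_{J}'\Pf_{J}(B)$ with $\mu'_{I} = \mu_{I}$. Next we pick $i \in I$ and fix the $2m-1$ entries $b_{ij}$ with $j \in I\setminus\{i\}$. We are left with a combination of the $\Pf_{J}(B)$ with $J \subset I \setminus \{i\}$, in which $J = I \setminus\{i,j\}$ has the coefficient $\mu_{I}b_{ij}+\mu'_{J}$. These coefficients vanish simultaneously for at most one of the $|\F|^{2m-1}$ choices. For all other choices the induction hypothesis applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{PrimeCoefficients}]
(1) We replace $M$ by $4M^{2}$. The form $g-c(1)\vartheta_{\nu}$ is supported on exponents prime to $M$, its first coefficient vanishes, and it agrees with $g$ at non-square exponents. Let $\gamma$ be one of its coefficients of minimal valuation, so that $v(\gamma) < e$. We consider
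\[
\gamma^{-1}(g-c(1)\vartheta_{\nu})\,\theta = \sum_{n}b(n)q^{n} \in M_{2}(M,\nu).
\]
We have $v(b(n)) \geq 0$ for all $n$, and $b(1) = 0$. Since $\theta \equiv 1 \ (2)$, there is an $n_{1}$ prime to $M$ with $v(b(n_{1})) = 0$, and
\begin{align}\label{Comparison}
b(n) \equiv c(n)/\gamma \pmod{2} \qquad \text{for non-square } n.
\end{align}

The operators $T_{p}$ with $p \nmid M$ are simultaneously diagonalizable on $M_{2}(M,\nu)$. Hence there are systems of eigenvalues $a_{1}(n),\dots,a_{s}(n)$ and algebraic numbers $\gamma_{i}$ with $b(n) = \sum_{i}\gamma_{i}a_{i}(n)$ for $(n,M) = 1$. Let $\calO$ be the ring of integers of a sufficiently large finite extension of $\Q_{2}$, and let $k$ be its residue field. There are continuous representations $\varrho_{i}: \calG_{M} \to \GL_{2}(\calO)$ with $\tr\varrho_{i}(\Frob_{p}) = a_{i}(p)$. They all have the same determinant $\delta$, given by $\delta(\Frob_{p}) = \nu(p)p$.

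Put $t(\sigma) = (\tr \varrho_{i}(\sigma))_{i} \in \calO^{s}$. By the Cayley-Hamilton theorem,
\[
t(\sigma)t(\tau) = t(\sigma\tau)+\delta(\tau)t(\sigma\tau^{-1}).
\]
So if $\mathcal{I}$ denotes the $\calO$-span of all $t(\sigma)$, then $\mathcal{R} = \calO+\mathcal{I}$ is a subring of $\calO^{s}$ and $\mathcal{I}$ is an ideal in it. By the Hecke relations, $\mathcal{R}$ contains $(a_{i}(n))_{i}$ for every $n$ prime to $M$.

The linear form $\Lambda(x) = \sum_{i}\gamma_{i}x_{i}$ satisfies $\Lambda(1) = b(1) = 0$ and $\Lambda(t(\Frob_{p})) = b(p)$. Since the Frobenius elements are dense, it maps $\mathcal{R}$ to $\calO$. Let $\bar{\Lambda}: \mathcal{R} \to k$ be its reduction. It is non-zero because $b(n_{1})$ is a unit, and it vanishes on $\calO$. Therefore the locally constant class function $\bar{\Lambda}\circ t$ is not identically zero, and
\[
\calP = \{p \nmid M : \bar{\Lambda}(t(\Frob_{p})) \neq 0\}
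\]
is a Chebotarev set. By \eqref{Comparison}, its elements satisfy $v(c(p)) = v(\gamma) < e$. In particular they lie in $\calC$.

(2) Roots of unity of $2$-power order reduce to $1$ in $k$, and so do the values of $\delta$. By \eqref{HeckeCongruence} and \eqref{Comparison} we have $b(p'p^{2}) = (a_{p}+1)b(p')$ in $k$. On the other hand, $a_{i}(p^{2}) = a_{i}(p)^{2}-\delta(\Frob_{p})$. Using Chebotarev's theorem we obtain
\begin{align}\label{SquareRelation}
\bar{\Lambda}\big(t(\tau)t(\sigma)^{2}\big) = \tr\varrho_{\lambda}(\sigma)\cdot\bar{\Lambda}(t(\tau)) \qquad \text{for all } \sigma,\tau \in \calG_{M}.
\end{align}

Let $\T$ be the quotient of $\mathcal{R}$ by the ideal $\{x : \bar{\Lambda}(x\mathcal{I}) = 0\}$. It is a non-zero finite $k$-algebra, in which $t(\sigma)^{2} = \tr \varrho_{\lambda}(\sigma)$ by \eqref{SquareRelation}. Hence all squares in $\T$ lie in $k$, which means that $\T = k \oplus \m$ is local with $x^{2} = 0$ for $x \in \m$. We choose $\sigma_{0}$ with $\tr\varrho_{\lambda}(\sigma_{0}) \neq 0$. Then
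\[
\mu(x) = \bar{\Lambda}\big(x\,t(\sigma_{0})^{2}\big)/\tr\varrho_{\lambda}(\sigma_{0})
\]
is a well-defined $k$-linear form on $\T$, and $\mu \circ t = \bar{\Lambda}\circ t$ by \eqref{SquareRelation}.

The map $\mathcal{R} \to \T$ factors through one local factor of $\mathcal{R}$. The traces of the $\varrho_{i}$ belonging to this factor reduce to $(\tr\varrho_{\lambda})^{1/2}$, and their determinants reduce to $1$. By the Brauer-Nesbitt theorem, their reductions are obtained from $\varrho_{\lambda}$ by taking square roots of all entries, so they are absolutely irreducible. By Carayol's theorem (\cite{Carayol}, Th\'eor\`eme~2), their product can be realized over this local factor. In this way we get a continuous representation
\[
\Pi: \calG_{M} \to \SL_{2}(\T)
\]
with trace $t$. Its reduction modulo $\m$ has the same kernel as $\varrho_{\lambda}$, and we can assume that it has the image $\SL_{2}(\F)$, where $\F = \F_{\lambda}$.

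We apply Lemma~\ref{GroupLemma} to $H = \Pi(\calG_{M})$. It shows that $\Pi(\calG_{M}^{2}) = H_{0}$ is perfect, and that the coset of $\calG_{M}^{2}$ belonging to $\calC$ is mapped onto $z_{0}H_{0}$ for some $z_{0} \in 1+\m$. Thus the density of $\calP$ in $\calC$ is the proportion of $h \in H_{0}$ with $\mu_{0}(\tr h) \neq 0$, where $\mu_{0}(x) = \mu(z_{0}x)$. This proportion is positive by (1). The matrices in $H_{0}$ have entries in the $k$-algebra generated by $X$, so $\mu_{0}$ satisfies the assumption of Lemma~\ref{PfaffianLemma}.

Let $h \in H_{0}$ be an element whose reduction has non-zero trace. We claim that $\tr h \in k^{\times}Z_{X}$. Write $h = h'h''$, where $h'$ and $h''$ are powers of $h$ of odd order and of $2$-power order. The reduction of $h$ has odd order and does not have the eigenvalue $1$. Hence $h'' \in \mathcal{K}$, and $\pr(h'') = 0$ because $h''$ commutes with $h$. So $h'' \in Z_{X}$. Further, $h'$ is a square, hence so is its trace, which therefore lies in $k$. This proves the claim.

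By the claim and Lemma~\ref{PfaffianLemma}, the function $\mu_{0}\circ \tr$ vanishes on a proportion of at most $1/(|\F|-1)$ of the coset $hZ_{X}$. The remaining cosets lie over the matrices of trace zero in $\SL_{2}(\F)$. Their proportion is $|\F|/(|\F|^{2}-1) < 1/(|\F|-1)$. Adding the two contributions finishes the proof.
\end{proof}

\section{Reductions of Heegner points and ternary theta functions}

We now construct modular forms to which Theorem~\ref{PrimeCoefficients} applies, and whose coefficients detect Heegner points of infinite order.

\begin{Theorem}\label{HeegnerForm}
Let $(d_{0},\Delta)$ be a Heegner pair with $y_{\beta}(d_{0},\Delta) \neq 0$, and let $M$ be a positive multiple of $8N\Delta$ which is prime to $d_{0}$. There is a prime $\ell \nmid Md_{0}$ with the following property. Let $\calC$ be the square class of $n_{0} = |d_{0}|$ modulo $M\ell$. For every embedding $\Qbar \to \Qbar_{2}$ there are a real number $e$ and a modular form $g = \sum_{n \in \calC}c(n)q^{n}$ of weight $3/2$ such that:
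\begin{enumerate}
\item The level of $g$ is a multiple of $M\ell$ with the same prime divisors, its character has $2$-power order, and the $c(n)$ are integers in a number field.
\item We have $v(c(n_{0})) < e$.
\item The congruences \eqref{HeckeCongruence} hold.
\item If $p \in \calC$ is a prime with $v(c(p)) < e$, then $\ord(G,p^{*}) \leq 1$.
\end{enumerate}
\end{Theorem}

The prime $\ell$ is provided by the next lemma.

\begin{Lemma}\label{KummerLemma}
Let $P \in A(\Qbar)$ be a point of infinite order with $\sigma P = \eta(\sigma)P$ for a character $\eta: \Gal(\Qbar/\Q) \to \{\pm 1\}$. Let $K$ be an imaginary quadratic field, and let $j \geq 0$. There are infinitely many primes $\ell$, inert in $K$, such that for a place of $\Qbar$ above $\ell$ and all $\lambda \mid 2$ the $\lambda$-primary part of the reduction of $P$ is not killed by $2^{j}$.
\end{Lemma}

\begin{proof}
Let $F = K(P)$ and $F_{\infty} = F(A[2^{\infty}])$. We write $T_{2}A = \bigoplus_{\lambda}T_{\lambda}$ and $V_{\lambda} = T_{\lambda}\otimes \Q$. Choose points $P_{n}$ with $P_{0} = P$ and $2P_{n+1} = P_{n}$. Then $\partial(\tau) = (\tau P_{n}-P_{n})_{n}$ defines a homomorphism $\Gal(\Qbar/F_{\infty}) \to T_{2}A$, and $\partial(\sigma\tau\sigma^{-1}) = \eta(\sigma)\sigma\partial(\tau)$ for $\sigma \in \Gal(\Qbar/\Q)$.

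By the Mordell-Weil theorem, the Kummer class of $P$ in $H^{1}(F,V_{\lambda})$ is non-zero. The group $\Gal(F_{\infty}/F)$ contains a non-trivial homothety by \cite{Bogomolov}, so $H^{1}(F_{\infty}/F,V_{\lambda}) = 0$. Thus each component $\partial_{\lambda}$ is non-zero. Since $V_{\lambda}$ is irreducible (see \cite{RibetNebentypus}), the image of $\partial_{\lambda}$ spans it.

Complex conjugation $\sigma_{\infty}$ has both eigenvalues $\pm 1$ on $V_{\lambda}$. Hence all components of the homomorphism
\[
\tau \mapsto \partial\big((\sigma_{\infty}\tau)^{2}\big) = (1+\eta(\sigma_{\infty})\sigma_{\infty})\partial(\tau)
\]
are non-zero. Their kernels have infinite index, so there is a $\tau$ whose image $t$ has $t_{\lambda} \neq 0$ for all $\lambda$. We choose $n$ with $2^{j}t_{\lambda} \notin 2^{n}T_{\lambda}$ for all $\lambda$.

By Chebotarev's theorem there are infinitely many $\ell\nmid 2N$ with a place above them whose Frobenius agrees with $\sigma_{\infty}\tau$ on $F(A[2^{n}],P_{n})$. Such an $\ell$ is inert in $K$, and the reductions of $P$ and of $A[2^{n}]$ are defined over $\F_{\ell^{2}}$. The $\calO_{G}$-linear map $A(\F_{\ell^{2}}) \to A[2^{n}]$ given by $x \mapsto (\Frob_{\ell}^{2}-1)(x/2^{n})$ sends the reduction of $P$ to $t \bmod 2^{n}$. This implies the assertion.
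\end{proof}

\begin{proof}[Proof of Theorem \ref{HeegnerForm}]
We begin with the choice of the data. Let $P$ be one of the points $y_{\beta}(d_{0},\Delta)$, and write $y_{\beta}(d_{0},\Delta) = \varepsilon_{\beta}P$ with $\varepsilon_{\beta} = \pm 1$. The classes $\beta$ lie in one coset of the $2$-torsion of $(\Z/2N\Z)^{\times}$, so they have distinct images in the largest $2$-group quotient. By Fourier inversion there is a character $\psi$ modulo $2N$ of $2$-power order with
\[
\alpha = \sum_{\beta}\psi(\beta)\varepsilon_{\beta} \neq 0.
\]
We take an integer $j \geq v(12\alpha)$ for all embeddings. Lemma~\ref{KummerLemma}, with $K = \Q(\sqrt{d_{0}\Delta})$, gives a prime $\ell \nmid 6Md_{0}$ and a place above it. Reduction at this place is denoted by a tilde. We also fix a character $\omega$ of $\F_{\ell^{2}}^{\times}$ of $2$-power order with $\omega(-1) = \psi(-1)\chi_{\Delta}(-1)$. Both $\psi$ and $\omega$ are extended by zero.

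Let $\mathcal{S}$ be the finite set of supersingular points $s = (E,C)$ of $X_{0}(N)$ over $\overline{\F}_{\ell}$, and let $\mathcal{A}$ be the finite $\calO_{G}$-module generated by the points $\tilde{\Phi}(s)$. Since $\ell$ is inert in $K$, it contains $\tilde{P}$. Let $\lambda$ be the prime determined by the given embedding. Projection to a suitable cyclic summand gives an $\calO_{G}$-linear map
\[
\kappa: \mathcal{A} \to \calO_{G}/\lambda^{h} \qquad \text{with} \qquad 2^{j}\kappa(\tilde{P}) \neq 0.
\]
We put $e = v(\lambda^{h})$ and choose $u: \mathcal{S} \to \calO_{G}$ with $u(s) \equiv \kappa(\tilde{\Phi}(s)) \ (\lambda^{h})$. The Hecke equivariance of $\Phi$ implies, for $p \nmid N\ell$, that
\begin{align}\label{Eigenfunction}
(T_{p}u)(s) = \sum_{W}u(s/W) \equiv a_{p}u(s) \pmod{\lambda^{h}},
\end{align}
where $W$ runs through the subgroups of order $p$ of $E$.

(1) For $s = (E,C)$ let $L_{s}$ be the ternary lattice of endomorphisms of $E$ of trace zero, with the quadratic form $\deg x = -x^{2}$. We attach three invariants to $x \in L_{s}$.

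First, we call $x$ \emph{compatible} if $(1+x)/2$ is an endomorphism of $E$ which preserves $C$. It then acts on $C$ by $(1+\beta(x))/2$ for a unique odd class $\beta(x)$ modulo $2N$.

Second, $x$ acts on the tangent space by a scalar $dx$. It lies in $\F_{\ell^{2}}$, since its square is $-\deg x$.

Third, let $e_{\Delta}$ be the Weil pairing on $E[\Delta]$. Let $\zeta_{\Delta}$ be the value of the Weil pairing at $(1/|\Delta|,z/|\Delta|)$ on the complex curve $\C/(\Z+\Z z)$, which does not depend on $z$ in the upper half-plane. We define a quadratic form $q_{x}: E[\Delta] \to \Z/\Delta\Z$ by
\[
e_{\Delta}(T,xT) = \tilde{\zeta}_{\Delta}^{\,2q_{x}(T)}.
\]
If $\Delta \mid \deg x$, then $x$ is nilpotent on $E[\Delta]$, so modulo each prime divisor of $\Delta$ the form $q_{x}$ is a multiple of the square of a linear form. Hence $\chi_{\Delta}$ has the same value $\chi(x)$ at all units represented by $q_{x}$. We put $\chi(x) = 0$ if there is no such unit or if $\Delta \nmid \deg x$.

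Now let $\phi_{s}(x) = \psi(\beta(x))\omega(dx)\chi(x)$ if $x$ is compatible, and $\phi_{s}(x) = 0$ otherwise. This function is periodic modulo $2N\Delta\ell$. For $a$ prime to $2N\Delta\ell$ it satisfies
\begin{align}\label{Homogeneity}
\phi_{s}(ax) = \psi(a)\omega(a)\chi_{\Delta}(a)\phi_{s}(x).
\end{align}
In particular, it is even. We define
\[
\sum_{n}C_{u}(n)q^{n} = \sum_{s \in \mathcal{S}}\frac{12\,u(s)}{|\Aut s|}\sum_{x \in L_{s}}\phi_{s}(x)q^{\deg x}, \qquad g = \sum_{n \in \calC}C_{u}(|\Delta| n)q^{n}.
\]
The spaces $L_{s}\otimes \Q$ are all isometric, $\det L_{s}$ only involves the primes $2$ and $\ell$, and $|\Aut s|$ divides $12$. So (1) follows from Section~\ref{HalfIntegral}.

(2) and (4). Let $n \in \calC$ be either $n_{0}$ or a prime, and let $d = \pm n$ have the sign of $d_{0}$. Then $(d,\Delta)$ is a Heegner pair, and $\ell$ is inert in $\Q(\sqrt{D})$, where $D = d\Delta$. The only roots of unity in this field are $\pm 1$. Counting orbits under $\Aut s$, we find for $m \geq 1$ that
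\begin{align}\label{ClassSum}
C_{u}(m^{2}|D|) = 6\sum_{(s,x)}u(s)\phi_{s}(x),
\end{align}
where the sum runs over the isomorphism classes of pairs with $x^{2} = m^{2}D$.

For $m = 1$ we have $dx = \pm\widetilde{\sqrt{D}}$, and the two signs contribute equally because $\phi_{s}$ is even. By Deuring's lifting theorem (see \cite{GZsingular}, Proposition~2.7), reduction is a bijection from the classes of compatible triples $(E,C,x)$ over $\Qbar$ with $dx = \sqrt{D}$ to the classes of compatible triples over $\overline{\F}_{\ell}$ with $x^{2} = D$ and $dx = \widetilde{\sqrt{D}}$. The former classes are represented by
\[
E = \C/(\Z+\Z z_{Q}), \qquad C = \langle 1/N\rangle, \qquad x = \sqrt{D},
\]
where $Q = [a,b,c]$ runs through $\calQ_{N,D,\beta}^{+}/\Gamma_{0}(N)$ for all $\beta$. We have $x\cdot 1 = b+2az_{Q}$ and $x\cdot z_{Q} = -2c-bz_{Q}$. This gives $\beta(x) = \beta$ and $q_{x}\big((k+lz_{Q})/|\Delta|\big) = Q(k,-l)$, so $\chi(x) = \chi_{\Delta}(Q)$. Both invariants are preserved by reduction. Therefore
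\begin{align}\label{CoefficientFormula}
c(n) \equiv 12\,\omega\big(\widetilde{\sqrt{D}}\big)\sum_{\beta}\psi(\beta)\,\kappa\big(\tilde{y}_{\beta}(d,\Delta)\big) \pmod{\lambda^{h}}.
\end{align}

For $n = n_{0}$ the right-hand side is a root of unity times $12\alpha\,\kappa(\tilde{P})$. A lift of $\kappa(\tilde{P})$ has valuation less than $e-j$, so (2) follows. If $n = p$ is a prime with $v(c(p)) < e$, then \eqref{CoefficientFormula} shows that $y_{\beta}(p^{*},\Delta) \neq 0$ for some $\beta$. Now (4) follows from \eqref{GrossZagier}.

(3) This is a version of Eichler's commutation relation. If $p' \notin \calC$, both coefficients in \eqref{HeckeCongruence} vanish. So let $p' \in \calC$, put $D = p'^{*}\Delta$, and let $p \nmid M\ell p'$.

Take a triple $(E',C',x')$ with $x'^{2} = D$ and a subgroup $W \subset E'$ of order $p$. Let $\pi: E' \to E = E'/W$ be the quotient map, and put $C = \pi C'$ and $x = \pi x'\hat{\pi}$. Then $x^{2} = p^{2}D$ and $x\pi = \pi\circ px'$. The isogeny $\pi$ identifies the $2N$-torsion and the tangent spaces of the two curves. Further, $e_{\Delta}(T,xT) = e_{\Delta}(\hat{\pi}T,x'\hat{\pi}T)$, so $\chi(x) = \chi(x')$. Hence
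\[
\phi_{(E,C)}(x) = \psi(p)\omega(p)\phi_{(E',C')}(x').
\]

By passing to dual isogenies we see that a given class $(E,C,x)$ with $x^{2} = p^{2}D$ arises once for each lattice which contains the Tate module $T_{p}E$ with index $p$ and is stable under $x/p$. If $x/p \notin \End(E)$, then $x$ has rank one on $E[p]$, and the only such lattice is $T_{p}E+(x/p)T_{p}E$. If $x/p \in \End(E)$, the lattices correspond to the eigenlines of $x/p$ on $E[p]$, and there are $1+\left(\frac{D}{p}\right)$ of them. Together with \eqref{Homogeneity} and \eqref{ClassSum}, this yields
\[
\psi(p)\omega(p)\,C_{T_{p}u}(|D|) = C_{u}(p^{2}|D|)+\left(\frac{D}{p}\right)\psi(p)\omega(p)\chi_{\Delta}(p)\,C_{u}(|D|).
\]
In view of \eqref{Eigenfunction}, we obtain \eqref{HeckeCongruence}.
\end{proof}

\section{Non-vanishing of prime twists and transcendence results}

Throughout this section, $\lambda_{1},\dots,\lambda_{s}$ denote large primes of $\calO_{G}$ such that the representations $\varrho_{\lambda_{i}}$ have pairwise distinct kernels. We put
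\[
\delta_{G} = \prod_{i=1}^{s}\frac{2}{|\F_{\lambda_{i}}|-1}.
\]

\begin{Theorem}\label{PrimeTwists}
Let $G \in S_{2}(N)$ be a newform, let $m \neq 0$ be an integer, and let $\calC$ be a square class.
\begin{enumerate}
\item There is a Chebotarev set of primes $p \in \calC$ with $\ord(G,mp) \leq 1$.
\item The primes with $\ord(G,mp) \geq 2$ have upper density at most $\delta_{G}$ in $\calC$.
\end{enumerate}
\end{Theorem}

\begin{Remark}
\begin{enumerate}
\item The first item does not require a large prime. It includes forms with complex multiplication and forms which are Eisenstein modulo $2$.
\item By the theorem of Kolyvagin and Logach\"ev \cite{KoL}, if $\ord(G,mp) \leq 1$ then the twist of $A$ by $mp$ has rank $\ord(G,mp)\dim A$ and a finite Tate-Shafarevich group. The twists by $p^{*}$ with $p \equiv 1$ and with $p \equiv -1 \ (8N)$ have opposite root numbers. So each of the ranks $0$ and $\dim A$ occurs on a Chebotarev set.
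\item If $2$ is inert in the coefficient field of $G$ and the image of $\varrho_{\lambda}$ is as big as possible, then $\delta_{G} = 2/(2^{\dim A}-1)$. Large primes with arbitrarily big $\F_{\lambda}$ exist by the work of Wiese \cite{Wiese}.
\end{enumerate}
\end{Remark}

\begin{proof}[Proof of Theorem \ref{PrimeTwists}]
The sign $\varepsilon = p^{*}/p$ is constant on $\calC$. We may replace $G$ by the newform attached to its twist by $\chi_{\varepsilon m}$, since this does not change the $\varrho_{\lambda}$. Thus it suffices to prove both items for $\ord(G,p^{*})$, for all $G$ and $\calC$. By subdividing $\calC$, we can assume that its modulus $M_{0}$ is divisible by $8N$.

By the theorem of Friedberg and Hoffstein, there is a fundamental discriminant $\Delta \neq 1$ of sign $-\varepsilon$ with $\ord(G,\Delta) \leq 1$, such that $\varepsilon n\Delta$ is a square in $\Z_{l}^{\times}$ for all $n \in \calC$ and all primes $l \mid M_{0}$. Put $M = M_{0}|\Delta|$, and let $\calC' \subset \calC$ be any square class modulo $M$. By the same theorem, there is a fundamental discriminant $d_{0} \neq 1$ with $\varepsilon d_{0} \in \calC'$ and $\ord(G,d_{0}) \leq 1$. Then $(d_{0},\Delta)$ is a Heegner pair. The sum $\ord(G,d_{0})+\ord(G,\Delta)$ is odd, hence equal to $1$, so $y_{\beta}(d_{0},\Delta) \neq 0$ by \eqref{GrossZagier}.

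Theorem~\ref{HeegnerForm} now gives a prime $\ell$ and a square class $\calC'' \subset \calC'$ modulo $M\ell$, which has density $1/2$ in $\calC'$. Applying Theorem~\ref{PrimeCoefficients}(1) to the resulting form $g$, for any embedding, we obtain the first item.

For the second item we take embeddings inducing $\lambda_{1},\dots,\lambda_{s}$. Theorem~\ref{PrimeCoefficients}(2) gives sets $\calP_{i} \subset \calC''$ on which $\ord(G,p^{*}) \leq 1$, and homomorphisms $\Pi_{i}$ on $\calG = \calG_{M\ell}$. We claim that $\calG^{2}$ maps onto $\prod_{i}\Pi_{i}(\calG^{2})$.

The groups $\SL_{2}(\F_{\lambda_{i}})$ are simple and non-abelian, and the kernels of the $\varrho_{\lambda_{i}}$ are distinct. So $\calG$ maps onto the product of any two of them. As this product is perfect, the same is true for $\calG^{2}$. Each group $\Pi_{i}(\calG^{2})$ is a perfect extension of $\SL_{2}(\F_{\lambda_{i}})$ by a $2$-group, so it has no other simple quotient. By Goursat's lemma, $\calG^{2}$ maps onto the product of any two of the $\Pi_{i}(\calG^{2})$. For perfect groups this implies the claim (see \cite{Ribet}, Lemma~5.2.2).

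It follows that the conditions $p \in \calP_{i}$ are independent on $\calC''$. Hence the set $\mathcal{E}$ of primes with $\ord(G,p^{*}) \geq 2$ has upper density at most $\delta_{G}$ in $\calC''$.

Let $\delta$ be the supremum of the upper densities of $\mathcal{E}$ in all square classes. The complement of $\calC''$ in $\calC'$ consists of one square class and of multiples of $\ell$. So the upper density of $\mathcal{E}$ in each $\calC'$, and therefore in $\calC$, is at most $(\delta_{G}+\delta)/2$. Since $\calC$ was arbitrary, we find $\delta \leq (\delta_{G}+\delta)/2$, that is, $\delta \leq \delta_{G}$.
\end{proof}

We return to harmonic Maass forms, with the notation of Section~\ref{Maass}.

\begin{Theorem}\label{Transcendence}
Let $f \in H_{1/2,\tilde{\rho}}$ have algebraic principal part. Suppose that its shadow is a non-zero multiple of the newform $g$ corresponding to $G \in S_{2}(N)$.
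\begin{enumerate}
\item Every square class of admissible primes contains a Chebotarev set of primes $p$ such that $c_{f}^{+}(p,r)$ is transcendental for all $r$ with $r^{2} \equiv p^{*} \ (4N)$.
\item Among the admissible primes, those for which one of these coefficients is algebraic have upper density at most $\delta_{G}$.
\end{enumerate}
\end{Theorem}

\begin{proof}
By \cite{BF}, Proposition~3.5, the inner product $\gamma = (g,\xi_{1/2}f) \neq 0$ is obtained by pairing the coefficients of $g$ with the principal part of $f$. Hence it is algebraic, and $f-\gamma f_{g}$ is weakly holomorphic with algebraic principal part.

The weakly holomorphic forms have a basis with rational coefficients by \cite{McGraw}. So the coefficients of $f-\gamma f_{g}$ are algebraic up to those of a holomorphic form of weight $1/2$. Such a form is supported on square indices (see \cite{BS}, Section~2.1). Therefore \eqref{BruinierOno} also holds for $f$. Since $\ord(G,p^{*})$ is odd for admissible $p$, both items follow from Theorem~\ref{PrimeTwists} with $m = \epsilon$.
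\end{proof}

We close with a consequence for more general shadows and for the twisted Borcherds products $\Psi_{\Delta,r}(z,f)$ of \cite{BO}, Theorem~6.1. It should be compared with the mock theta functions constructed in \cite{BS}, whose twisted Borcherds products all have characters of finite order.

\begin{Corollary}
Let $f \in H_{1/2,\tilde{\rho}}$ have algebraic principal part, and suppose that its shadow is not orthogonal to the newform $g$ corresponding to $G$. Then there is an integer $n_{1}$ such that the following statements hold for a set of admissible primes $p$ which contains a Chebotarev set and has relative lower density at least $1-\delta_{G}$.
\begin{enumerate}
\item For every $r$ with $r^{2} \equiv p^{*} \ (4N)$, one of the coefficients $c_{f}^{+}(pn^{2},rn)$ with $1 \leq n \leq n_{1}$ is transcendental.
\item If $f$ has real holomorphic coefficients and integral principal part, then the character of $\Psi_{p^{*},r}(z,f)$ has infinite order.
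\end{enumerate}
\end{Corollary}

\begin{proof}
The orthogonal projection onto $\C g$ is a polynomial with algebraic coefficients in the Hecke operators at primes not dividing $N$. These operators commute with $\xi_{1/2}$ up to rational factors (see \cite{BO}, Section~7). Hence there is such a polynomial $T$ for which $f|T$ satisfies the assumptions of Theorem~\ref{Transcendence}.

The coefficient $c^{+}_{f|T}(p,r)$ is an algebraic linear combination of the $c_{f}^{+}(pn^{2},rn)$, with $n$ bounded in terms of $T$. This gives the first item. By \cite{BO}, Theorem~6.2, the character of $\Psi_{p^{*},r}(z,f)$ has finite order only if all $c_{f}^{+}(pn^{2},rn)$ are rational, which gives the second.
\end{proof}

\end{document}
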